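\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fil}{Fil}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\begin{document}
\title[Dual complexes on regular schemes]{Dual complexes on regular schemes, valuations, and simple homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a simple normal crossing boundary in a regular scheme which is proper over an arbitrary Noetherian base. We prove that the simple homotopy type of its dual complex depends only on the proper birational class of the complement. Nothing is assumed about the characteristic, excellence, resolution of singularities or weak factorization. The main step is a deformation, built from Witt vectors, of the space of valuations of a regular local ring of mixed characteristic.
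\end{abstract}
\maketitle

The dual complex $\Sigma_E$ of a simple normal crossing (SNC) divisor $E=\bigcup E_i$ has one simplex with vertex set $J$ for each connected component of $E_J=\bigcap_{i\in J}E_i$. Blowing up changes this complex, but in characteristic zero its homotopy type survives. For resolutions of isolated singularities this goes back to Kontsevich and Soibelman \cite{ks} and Stepanov \cite{step}. Arapura, Bakhtary and W{\l}odarczyk \cite[Theorem 0.1]{abw} proved that, for a smooth complete complex variety $X$, the homotopy type of $\Sigma_E$ is determined by the proper birational class of $X-E$. They also allowed $E$ to have components of higher codimension; we call such an $E$ an SNC set. Payne \cite{payne} obtained the finer invariance of the simple homotopy type for complex boundary divisors. These proofs use weak factorization \cite{akmw}. Our main result holds for all regular schemes which are proper over a base.

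\begin{thm}\label{main}
Let $S$ be a Noetherian scheme, let $X$ and $X'$ be regular schemes proper over $S$, and let $E\subset X$ and $E'\subset X'$ be SNC sets. If $X-E$ and $X'-E'$ are properly birational over $S$, then $\Sigma_E$ and $\Sigma_{E'}$ are simple homotopy equivalent.
\end{thm}

Simple homotopy cannot be replaced by homeomorphism, as one sees by blowing up a point of $E$. For the ordinary homotopy type we do not even need a base.

\begin{thm}\label{main2}
Let $X\leftarrow Z\to X'$ be proper birational morphisms of Noetherian schemes with $X,X'$ regular. Let $E\subset X$ and $E'\subset X'$ be SNC sets with the same inverse image in $Z$. Then $\Sigma_E$ and $\Sigma_{E'}$ are homotopy equivalent. They are simple homotopy equivalent if $X$ is separated and of finite type over an excellent scheme of dimension at most $2$.
\end{thm}

We do not know whether the last hypothesis can be dropped when there is no common base as in Theorem \ref{main}.

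Let us compare these statements with earlier work. Weak factorization holds for quasi-excellent schemes of characteristic zero \cite{at}, so the known arguments extend to that setting. Over $\mathbb C$, the minimal model program gives further invariance results \cite{dfkx,burke}. Over a perfect field, Thuillier \cite{th} proved invariance of the ordinary homotopy type using Berkovich spaces; Payne \cite[\S1]{payne} remarks that the results of \cite{abw} are accessible in the same way. For SNC models over a complete discrete valuation ring, Nicaise \cite[\S2.4]{nicaise} states that the skeleton is a strong deformation retract of the analytic generic fibre, which implies homotopy invariance for such models. This rests on \cite{ber99,th} when the special fibre is reduced, or when the model is defined over a curve in equal characteristic. The general case is deferred there to a later publication, and we have not found a proof of it in mixed characteristic. To our knowledge, Theorem \ref{main} is new for varieties over a field of positive characteristic as a statement about simple homotopy. In mixed characteristic it appears to be new even for the ordinary homotopy type.

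Like Thuillier, we compare both complexes with a space of valuations. In equal characteristic one moves a valuation towards a monomial one by substituting $x_i(1+y_i)$ for the coordinates $x_i$ and applying a Gauss valuation in $y$ (\cite[\S6.1]{ber90}, \cite{th}). In mixed characteristic the coordinates satisfy a relation $p=h(x)$, which this substitution destroys. The remedy is to let $p$ move too, by passing to Witt vectors. The idea that Witt vectors carry such homotopies is due to Kedlaya \cite{ked}, who constructed one for the Witt ring of a perfect ring. Here it is carried out for every regular local ring. To see that the resulting equivalence is simple, we use de Jong's Galois alterations, whose use in the topology of analytic spaces goes back to Berkovich \cite{ber99}.

Sections 1 and 2 collect preliminaries on topology and valuations. Section 3 contains the local construction, and Section 4 deduces homotopy invariance for divisors. Sections 5 and 6 show that the equivalence is simple. In Section 7 we treat SNC sets and give applications to singularities and degenerations.

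All schemes are Noetherian. A morphism is birational if it restricts to an isomorphism between dense open subsets. Two $S$-schemes are \emph{properly birational} if a third one has proper birational $S$-morphisms to both. An \emph{SNC set} in a regular scheme $X$ is a nowhere dense closed subset $E$ with the following property: at each closed point $x$, the components $E_i$ through $x$ are defined by subsets of one regular system of parameters of $\widehat\OO_{X,x}$. Its \emph{strata} are the connected components of the regular schemes $E_J$, and $\Sigma_E$ is defined as for divisors.

\section{Properties of cell-like spaces}

Compact spaces are Hausdorff, but need not be metrizable. Fix a finite polyhedron $K$. For a compact space $F$, let $\Map(F)$ be the singular complex of the space of maps $F\to K$. Since $K$ is an absolute neighbourhood retract, we have two standard properties.
\begin{enumerate}
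\item[(M1)] If $A\subset F$ is closed, then $\Map(F)\to\Map(A)$ is a Kan fibration. So $\Map$ turns pushouts along closed inclusions into homotopy pullbacks.
\item[(M2)] For a decreasing filtered family of compact sets $F_i$, the map $\varinjlim\Map(F_i)\to\Map(\bigcap F_i)$ is a weak equivalence.
\end{enumerate}
Both pass to the subspaces of maps with prescribed values used below.

Call $F$ \emph{cell-like} if the inclusion of the constant maps in $\Map(F)$ is a weak equivalence for every $K$. Equivalently, $F$ is nonempty and the based mapping spaces $\Map_*(F)$ are weakly contractible. A contractible compact space is cell-like. By (M1), if $A\subset F$ is closed and both $A$ and $F/A$ are cell-like, then so is $F$. Every map from a cell-like space to a CW complex is null-homotopic. In particular, a cell-like space is \emph{acyclic}: it has the integral \v Cech cohomology of a point.

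The next lemma is a form of the Vietoris--Smale theorem.

\begin{lemma}\label{smale}
Let $\rho:F\to\Sigma$ be a map from a compact space to a finite polyhedron, with cell-like fibres and a section $\sigma$. Then every map $\alpha:F\to K$ is homotopic to $\alpha\sigma\rho$.
\end{lemma}

\begin{proof}
For a subpolyhedron $A\subset\Sigma$, let $M(A)\subset\Map(\rho^{-1}A)$ consist of the maps which agree with $\alpha$ on $\sigma(A)$. Its base point is $\alpha\sigma\rho$. We show that $M(A)$ is weakly contractible, by induction on $\dim A$. For a point this is the hypothesis. By (M1) we may assume that $A$ is a convex polytope. If a hyperplane cuts $A$ into $A_1$ and $A_2$, then $M(A)\simeq M(A_1)\times M(A_2)$ by (M1) and induction. A nontrivial element of $\pi_nM(A)$ therefore stays nontrivial on $A_1$ or on $A_2$. Repeating this, it stays nontrivial on a nested sequence of polytopes shrinking to a point. This contradicts (M2).
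\end{proof}

We quote four theorems.
\begin{enumerate}
\item[(T1)] A map of compact spaces with acyclic fibres induces an isomorphism on \v Cech cohomology (Vietoris--Begle, \cite[\S6.9]{spanier}).
\item[(T2)] The quotient of a compact acyclic space by a finite group is acyclic (Floyd, \cite[III \S7]{bredon}).
\item[(T3)] A map of finite polyhedra with contractible fibres is a simple homotopy equivalence \cite{chapman}.
\item[(T4)] Consider two pushouts of finite complexes of the form $A_1\cup_{A_0}A_2$, where $A_0\subset A_1$ is a subcomplex and $A_0\to A_2$ is cellular. A map of diagrams which is a simple homotopy equivalence on $A_0$, $A_1$ and $A_2$ induces one on the pushouts (the sum formula, \cite[Theorem 2.1]{lueck}).
\end{enumerate}

\begin{lemma}\label{image}
If a cell-like space $F$ maps to a finite polyhedron $Q$ with acyclic fibres, then $Q$ is contractible.
\end{lemma}

\begin{proof}
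By (T1), $Q$ is acyclic. The map $F\to Q$ is null-homotopic, so it lifts to the universal cover of $Q$. The lift is constant on the fibres, which are connected, and so it descends to a section of the universal cover. Hence $Q$ is also simply connected.
\end{proof}

\section{Spaces of valuations}

A \emph{valuation} on a ring $A$ is a map $v:A\to[0,\infty]$ such that $v(0)=\infty$, $v(1)=0$, $v(ff')=v(f)+v(f')$ and $v(f+f')\ge\min(v(f),v(f'))$. Its \emph{centre} is the prime ideal $\{v>0\}$, and its \emph{support} is the prime ideal $\{v=\infty\}$. Valuations are ordered pointwise. They form a compact space $V(A)$ under pointwise convergence, and $V(A[1/f])$ is the closed subset $\{v(f)=0\}$.

Gluing along closed subsets gives a compact space $V(X)$, functorial in the scheme $X$. For a coherent ideal $I$, let $v(I)$ be the least value of $v$ on the stalk of $I$ at the centre. This is continuous in $v$. For an effective Cartier divisor $D$, put $v(D)=v(\OO(-D))$. If $Z\to X$ is proper and is an isomorphism over an open set $W$, then $V(Z)\to V(X)$ is a homeomorphism over the set of valuations supported in $W$. This follows from the valuative criterion and compactness.

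We recall monomial valuations (cf.\ \cite[\S2.4]{mn}). Let $R$ be a regular local ring with regular system of parameters $x_1,\dots,x_n$. Every $f\in R$ is a finite sum $\sum u_\alpha x^\alpha$ with distinct exponents and unit coefficients. For $b\in[0,\infty]^n$ the formula
\begin{equation}\label{mono}
\mu_b(f)=\min_\alpha\,\langle\alpha,b\rangle
\end{equation}
defines a valuation, independent of the chosen expression. It is the smallest valuation with the values $b_i$ on the $x_i$, and it is continuous and increasing in $b$. It coincides with the corresponding monomial valuation of the localization at $(x_i: b_i>0)$.

Let $D=\sum D_i$ be an SNC divisor on a regular scheme $X$. Put
$$V(X,D)=\{v\in V(X): v(D)=1\}.$$
We identify this compact space with $\{0<v(D)<\infty\}/\R_{>0}$. There are maps
$$\rho:V(X,D)\to\Sigma_D,\qquad \sigma:\Sigma_D\to V(X,D),\qquad \rho\sigma=\mathrm{id},$$
defined as follows. The point $\rho(v)$ lies in the simplex of the smallest stratum containing the centre of $v$, and has barycentric coordinates $v(D_i)$. For $a$ in the interior of the simplex of a stratum $Y$, the valuation $\sigma(a)$ is $\mu_a$ at the generic point of $Y$. The map $\sigma$ is continuous by \eqref{mono}. To see that $\rho$ is continuous, cover $X$ by finitely many open sets $U$, each meeting only strata through one of its points. On the closed set $V(U,D\cap U)$, the map $\rho$ is given by $v\mapsto(v(D_i))$ in a single simplex.

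\section{Deforming the valuations of a regular local ring}

Let $(R,\mm,k)$ be a regular local ring with regular system of parameters $x_1,\dots,x_n$. Put $T=\{v\in V(R):v(\mm)>0\}$ and $b(v)=(v(x_1),\dots,v(x_n))$.

\begin{thm}\label{flow}
There is a continuous map $T\times[0,\infty]\to T$, $(v,t)\mapsto v_t$, such that
$$v_0=\mu_{b(v)}\le v_t\le v=v_\infty .$$
\end{thm}

Elements of $T$ extend uniquely to $\widehat R$, and this does not change the topology of $T$. So we assume that $R$ is complete. It suffices to construct valuations $v_t$ for $0<t<\infty$, continuous in $(v,t)$, which satisfy
\begin{gather}
\min(v(f),t)\le v_t(f)\le v(f),\label{est1}\\
\mu_{b(v)}(f)\le v_t(f)\le\mu_{b(v)}(f)+d_f\,t,\label{est2}
\end{gather}
where $d_f$ depends only on $f$. Indeed, these estimates give continuity at $t=\infty$ and at $t=0$.

We \emph{represent} $v$ by a homomorphism $\varphi:R\to O$ inducing it, where $O$ is the valuation ring of a complete algebraically closed field with value group $\R$. The valuation of $O$ is also written $v$, and $\kappa$ is its residue field.

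In equal characteristic the construction is the classical one. Write $R=k[[x]]$ and $f(x_1(1+y_1),\dots,x_n(1+y_n))=\sum\partial_\alpha(f)y^\alpha$, and set
$$v_t(f)=\min_\alpha\,\bigl(v(\partial_\alpha f)+t|\alpha|\bigr).$$
This is the pullback of a Gauss valuation on $O[[y]]$. Continuity and \eqref{est1} are immediate. The proof of \eqref{est2} given below applies with $O$ in place of $\Lambda$, with $\varphi(x_i)$ in place of $[c_i]$, and with $\Theta=0$.

From now on $R$ has mixed characteristic $(0,p)$. By Cohen's theorem,
$$R=P/(e),\qquad P=C[[x_1,\dots,x_n]],\qquad e=p-h,\qquad h=\sum_{i\le n}x_ih_i,$$
where $C$ is a Cohen ring of $k$. Let $\nn$ be the maximal ideal of $P$. Choose elements $x_j\in C$, $j\in J$, which lift a $p$-basis of $k$, and put $\Omega=\{1,\dots,n\}\sqcup J$. The map $\Z[x_j:j\in J]\to C$ is formally \'etale for the $p$-adic topologies (cf.\ \cite[\S1.2]{bm}). This gives the following lifting property.
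\begin{enumerate}
\item[(L)] Let $\mathfrak a$ be a nilpotent ideal of a ring $A$ in which $p$ is nilpotent. Let $P\to A/\mathfrak a$ be a homomorphism killing a power of $\nn$. Then any choice of lifts of the images of the $x_i$, $i\in\Omega$, extends to a unique lift $P\to A$.
\end{enumerate}
We also apply (L) to inverse limits of such rings.

We use the following standard facts \cite[\S3]{bms}. The tilt $O^\flat=\varprojlim_{a\mapsto a^p}O/p$ has a surjective multiplicative map $a\mapsto a^\sharp$ to $O$, and it is a valuation ring for $v(a)=v(a^\sharp)$. The ring of Witt vectors $\Lambda=W(O^\flat)$ is local, and is $(p,[a])$-adically complete when $v(a)>0$. There is a surjection $\Lambda\to O$ with $[a]\mapsto a^\sharp$, whose kernel is generated by a nonzerodivisor $\xi$. The case $pO=0$ is allowed.

Fix $0<t<\infty$. Let $B=\Lambda[y_i:i\in\Omega]$, and let $\mathfrak a=(\xi,y)$ be the kernel of $B\to O$. Let $\Fil^\gamma\subset B$ be the sum of the ideals $[a]\mathfrak a^m$ with $v(a)+mt\ge\gamma$. This multiplicative filtration does not depend on the choice of $\xi$. Let $\widehat B=\varprojlim B/\Fil^\gamma$, and let $w$ be the order function of the induced filtration on $\widehat B$. Let $w'$ be the valuation on $\widehat B$ given by reducing modulo $\xi$ and applying the Gauss valuation with $w'(y_i)=t$. Then $w\le w'$.

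\begin{lemma}\label{gauss}
Let $\Theta\in\widehat B$ have constant term $\xi$ and satisfy $w(\Theta-\xi)>t$. Then
$$\bar w(F)=\sup_{g\in\widehat B}w(F-g\Theta)$$
is a valuation on $\widehat B$. On finite sums $\sum[a_\alpha]y^\alpha$ its value is $\min_\alpha(v(a_\alpha)+t|\alpha|)$.
\end{lemma}

\begin{proof}
First we show that $w(\xi F)=w(F)+t$. The filtration is graded in $y$, so we may work in $\Lambda$. There, for $\gamma>0$, we have $\Fil^\gamma=[a]\Lambda+\xi\Fil^{\gamma-t}$ with $v(a)=\gamma$. Suppose that $\xi F=[a]g+\xi F'$ with $F'\in\Fil^{\gamma-t}$. Since $O$ is a domain, $g=\xi g'$. Hence $F=[a]g'+F'\in\Fil^{\gamma-t}$, as required.

Next we show that $w(F)=w'(F)$ implies $\bar w(F)=w(F)$. Suppose instead that $w(F-g\Theta)>w(F)$. Then $w(g\Theta)=w(F)<\infty$. Also $w(g(\Theta-\xi))>w(g)+t=w(g\xi)$, so $w(g\xi)=w(F)$ and $w(F-g\xi)>w(F)$. This gives $w'(F)=w'(F-g\xi)>w(F)$, a contradiction.

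Call a finite sum $F=\sum[a_\alpha]y^\alpha$ \emph{normal}. For such a sum, $\min(v(a_\alpha)+t|\alpha|)\le w(F)\le w'(F)$, and the two ends are equal. This proves the formula. If $F$ and $F'$ are normal, then
$$w(F)+w(F')\le w(FF')\le w'(FF')=w(F)+w(F'),$$
and therefore $\bar w(FF')=\bar w(F)+\bar w(F')$.

It remains to see that every $F$ is congruent to a normal polynomial modulo $(\Theta)+\Fil^\gamma$, for every $\gamma$. Modulo $\Fil^\gamma$ we may replace $F$ and $\Theta$ by polynomials. Write the coefficient of $y^\alpha$ as $[a_\alpha]+g_\alpha\xi$ and subtract $g_\alpha y^\alpha\Theta$. The only other terms affected have higher degree. Do this in order of increasing degree, until the degree exceeds $\gamma/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
\emph{Construction.} For $i\in\Omega$ choose $c_i\in O^\flat$ with $c_i^\sharp=\varphi(x_i)$. Since $v(p)>0$, the element $p$ is nilpotent in each $B/\Fil^\gamma$. By (L) there is a unique lift $\Phi:P\to\widehat B$ of $\varphi$ with
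$$\Phi(x_i)=[c_i](1+y_i).$$
Let $\lambda:P\to\Lambda$ be its constant term. Then $\lambda(e)$ lies in $(\xi)$. The map $\Lambda\to W(\kappa)$ kills $[c_1],\dots,[c_n]$, so it sends $\lambda(e)$ to $p$. It sends $\xi$ into $pW(\kappa)$. Hence $\lambda(e)$ is a unit multiple of $\xi$, and we take $\xi=\lambda(e)$. Put $\Theta=\Phi(e)$. Then
$$\Theta-\xi=-\sum_{i\le n}[c_i]\bigl((1+y_i)\Phi(h_i)-\lambda(h_i)\bigr)$$
has order at least $v(\mm)+t>t$. By Lemma \ref{gauss}, $v_t=\bar w\circ\Phi$ is a valuation on $P/(e)=R$.

\emph{Independence of choices.} Another choice of the $c_i$ has the form $\varepsilon_ic_i$ with $\varepsilon_i^\sharp=1$. The $\Lambda$-automorphism $1+y_i\mapsto[\varepsilon_i](1+y_i)$ of $B$ preserves $\mathfrak a$, hence the filtration. By the uniqueness in (L), it carries the old $\Phi$ to the new one. So $v_t$ does not depend on the $c_i$. Enlarging $O$ preserves normal polynomials and their values, so it does not change $v_t$ either. Finally, any two representations of $v$ embed in a third.

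\emph{The estimates.} We write $f$ also for a lift of $f$ to $P$. If $a^\sharp=\varphi(f)$, then $w(\Phi(f)-[a])\ge t$. Moreover $\widehat B\to O$ kills $\Theta$, and sends elements of order at least $\gamma$ to elements of valuation at least $\gamma$. This gives \eqref{est1}.

We have $v_t(x_i)=v(x_i)$ by Lemma \ref{gauss}, which gives the first inequality in \eqref{est2}. For the second, write $f=\sum u_\alpha x^\alpha$ as in \eqref{mono}, and let $d_f$ be the largest $|\alpha|$ that occurs. We may assume that $\mu_{b(v)}(f)$ is finite and is attained at $\alpha_0$. Then $\Phi(f)=[c^{\alpha_0}]F$, where
$$F=\sum_\alpha\Phi(u_\alpha)\,[c^\alpha/c^{\alpha_0}]\,(1+y)^\alpha .$$
Consider the homomorphism $\widehat B\to\kappa[[y_1,\dots,y_n]]$ induced by $\Lambda\to\kappa$ and $y_j\mapsto0$ for $j\in J$. It kills $\Theta$, and sends elements of order at least $\gamma$ to series of order at least $\gamma/t$. By the uniqueness in (L), it sends each $\Phi(u_\alpha)$ to a nonzero constant. The polynomials $(1+y)^\alpha$ are linearly independent, so $F$ goes to a nonzero polynomial of degree at most $d_f$. Hence $\bar w(F)\le d_ft$, which proves \eqref{est2}.

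\emph{Continuity for $0<t<\infty$.} By (L) there is a homomorphism
$$P\to\varprojlim_M P[y]/(\nn,y)^M,\qquad f\mapsto\sum\partial_\alpha(f)y^\alpha,$$
which lifts the identity and sends $x_i$ to $x_i(1+y_i)$. It does not depend on $v$, and $\Phi(f)=\sum\lambda(\partial_\alpha f)y^\alpha$ by uniqueness.

Fix $f$, $\gamma$ and $\epsilon>0$, and consider only pairs $(v,t)$ with $v(\mm)\ge\epsilon$ and $t\ge\epsilon$. Since $p=\xi+\lambda(h)$, we have $\lambda(\nn)\subset\Fil^\epsilon$. Choose $M\ge\gamma/\epsilon$. Modulo $(\nn,y)^M$, the expansions of $f$ and $e$ involve only finitely many variables. Let $\mathcal A$ be the finite set of exponents of degree less than $M$ in these variables. As $\lambda(\partial_0e)=\xi$, the equations
\begin{equation}\label{system}
\lambda(\partial_\alpha f)=[a_\alpha]+\sum_{\beta\le\alpha}g_\beta\,\lambda(\partial_{\alpha-\beta}e),\qquad\alpha\in\mathcal A,
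\end{equation}
can be solved successively for $a_\alpha\in O^\flat$ and $g_\alpha\in\Lambda$. Any solution gives $\Phi(f)\equiv\sum[a_\alpha]y^\alpha$ modulo $(\Theta)+\Fil^\gamma$. Hence
\begin{equation}\label{value}
\min(v_t(f),\gamma)=\min\Bigl(\gamma,\ \min_{\alpha\in\mathcal A}\bigl(v(a_\alpha)+t|\alpha|\bigr)\Bigr).
\end{equation}

Now let such pairs $(v_\nu,t_\nu)$ converge to $(v,t)$ along an ultrafilter. For each $\nu$ choose $\varphi_\nu:R\to O_\nu$, elements $c_{\nu,i}$, and a solution of \eqref{system}. The limit along the ultrafilter of the valuations of the $O_\nu$ is a valuation on $\prod O_\nu$. Represent it by a homomorphism $\prod O_\nu\to O$. Then the composite $R\to\prod O_\nu\to O$ represents $v$.

The tilt, its Witt ring, and the maps $\sharp$, $[\,\cdot\,]$ and $\Lambda\to O$ are functorial for $p$-adically complete rings and commute with products. So we obtain compatible maps $\prod O_\nu^\flat\to O^\flat$ and $\prod\Lambda_\nu\to\Lambda$. Take $c_i$ to be the image of $(c_{\nu,i})_\nu$. By the uniqueness in (L), the composite $P\to\prod\Lambda_\nu\to\Lambda$ is the corresponding map $\lambda$. Thus the chosen solutions map to a solution of \eqref{system} for $v$, and $v(a_\alpha)=\lim v(a_{\nu,\alpha})$. By \eqref{value}, the function $\min(v_t(f),\gamma)$ commutes with the limit. Since $f$, $\gamma$ and $\epsilon$ are arbitrary, continuity follows.
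\end{proof}

\section{Fibres of the retraction and homotopy invariance}

\begin{thm}\label{fibre}
Let $D$ be an SNC divisor on a regular scheme $X$. Let $I$ be a coherent ideal, $a\in\Sigma_D$, and $N$ a real number with $N\ge\sigma(a)(I)$. Then
$$F=\{v\in V(X,D):\rho(v)=a,\ v(I)\le N\}$$
is cell-like.
\end{thm}

\begin{proof}
Let $a$ be interior to the simplex of a stratum $Y$. After removing a closed subset of $X$, we may assume that $D=D_1+\dots+D_r$ and $Y=\bigcap D_i$. Then $F$ is defined by $v(D_i)=a_i>0$ and $v(I)\le N$, and all its points have centre in $Y$.

For $U\subset Y$, let $F(U)\subset F$ consist of the valuations with centre in $U$. For $y\in Y$, put $Y_y=\Spec\OO_{Y,y}$ and $Y_y^\circ=Y_y-\{y\}$. If $U$ is a nonempty open subset of $Y$ or of $Y_y$, then $F(U)$ is again a space of the kind considered in the theorem. It contains $\sigma(a)$, which we take as base point. We make two claims.
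\begin{enumerate}
\item If $y$ is the generic point, or if $F(Y_y^\circ)$ is cell-like, then $F(Y_y)$ is cell-like.
\item If $F(Y_y)$ and $F(Y_y^\circ)$ are cell-like for every $y\in Y$ for which they are nonempty, then $F$ is cell-like.
\end{enumerate}
Since $\dim Y_y^\circ<\dim Y_y<\infty$, these claims prove the theorem for finite dimensional $Y$ by induction, and then for all $Y$.

For (1), choose a regular system of parameters $x_1,\dots,x_n$ of $\OO_{X,y}$ such that $x_i$ defines $D_i$ for $i\le r$. The deformation of Theorem \ref{flow} preserves the numbers $v(x_i)$ and does not increase $v(I)$. So it preserves $F(\{y\})$. If $n=r$, it contracts $F(Y_y)=F(\{y\})$ to $\sigma(a)$.

If $n>r$, put $\delta(v)=\min_{i>r}v(x_i)$. Then $F(Y_y^\circ)$ is the zero set of $\delta$ in $F(Y_y)$. By compactness, the sets $\{\delta<\epsilon\}$ form a basis of neighbourhoods of the base point of $F(Y_y)/F(Y_y^\circ)$. The deformation preserves $\delta$, so it extends continuously to this quotient. It retracts the quotient onto the union of the base point and the valuations $\mu_{(a,b)}$ with $b\in(0,\infty]^{n-r}$ and $\mu_{(a,b)}(I)\le N$. This union is contracted by replacing each $b_i$ with $\min(b_i,s)$ and letting $s$ decrease from $\infty$ to $0$. Thus the quotient is contractible, and $F(Y_y)$ is cell-like.

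For (2) we use Noetherian induction in the manner of Brown and Gersten \cite{bg}. Let $\alpha\in\pi_m\Map_*(F)$. It is trivial on $F(Y_\eta)$, where $\eta$ is the generic point. By (M2) it is trivial on $F(U)$ for some nonempty open $U$. Take $U$ maximal, and suppose that $y$ is a generic point of $Y-U$. Then $F(U)\cap F(Y_y)=F(Y_y^\circ)$. By (M1) and the hypothesis, the restriction
$$\Map_*\bigl(F(U)\cup F(Y_y)\bigr)\to\Map_*(F(U))$$
is a weak equivalence. So $\alpha$ is trivial on $F(U)\cup F(Y_y)$. This set is the intersection of the sets $F(U\cup U')$, where $U'$ runs over the open neighbourhoods of $y$. Now (M2) contradicts the maximality of $U$. Hence $U=Y$ and $\alpha$ is trivial.
\end{proof}

Let $D$ and $D'$ be SNC divisors on regular schemes $X$ and $X'$. A \emph{correspondence} between them is a pair of proper birational morphisms $X\leftarrow Z\to X'$ such that $D$ and $D'$ have the same inverse image in $Z$, as sets. Choose a dense open set $W\subset Z$ which maps isomorphically onto open subsets of $X$ and $X'$, and identify it with these subsets. By separatedness, $W$ is the full inverse image of each of them.

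On $Z$, each of $D$ and $D'$ is bounded by a multiple of the other. So the valuations supported in $W$ with $0<v(D)<\infty$, taken up to scaling, form a common subspace $L$ of $V(X,D)$ and $V(X',D')$. It contains the images of $\sigma$ and $\sigma'$, since these valuations are supported at generic points. Define
$$\psi=\rho'\sigma:\Sigma_D\to\Sigma_{D'}.$$

\begin{thm}\label{he}
The map $\psi$ is a homotopy equivalence. Up to homotopy, it is the only map such that $\psi\rho\simeq\rho'$ on every compact subset of $L$.
\end{thm}

\begin{proof}
Let $I$ be the ideal of $X-W$, and put $L_N=\{v\in V(X,D):v(I)\le N\}$. These are compact subsets of $L$, and every compact subset of $L$ lies in one of them. For large $N$ we have $\sigma(\Sigma_D)\subset L_N$, and $\rho:L_N\to\Sigma_D$ has cell-like fibres by Theorem \ref{fibre}. Lemma \ref{smale} gives $\rho'\simeq\rho'\sigma\rho=\psi\rho$ on $L_N$.

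Composing with $\sigma$ proves uniqueness. Composing with $\sigma'$ gives $\mathrm{id}\simeq\psi\circ\rho\sigma'$. By symmetry, $\rho\sigma'$ is also a left homotopy inverse of $\psi$.
\end{proof}

\section{Boundary divisors and Galois alterations}

We use the following theorem of de Jong \cite[5.13, 5.15]{dj}. Let $Z$ be integral, separated and of finite type over an excellent scheme of dimension at most $2$, and let $Z_0\subsetneq Z$ be closed. Then there are an integral regular scheme $\tilde Z$, a proper surjective generically finite morphism $\tilde Z\to Z$, and a finite group $G$ acting on $\tilde Z$ over $Z$, with two properties. The extension $k(\tilde Z)^G/k(Z)$ is purely inseparable, and the inverse image of $Z_0$ is contained in an SNC divisor. We call this a \emph{Galois alteration} of $(Z,Z_0)$.

\begin{prop}\label{alt}
Suppose that $Z$ is integral in a correspondence, and that $Z$ together with the inverse image of $D$ has a Galois alteration. Then $\psi$ is a simple homotopy equivalence.
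\end{prop}

\begin{proof}
The reduced inverse image $\tilde D\subset\tilde Z$ of $D$ is a $G$-stable SNC divisor. Denote its retraction and section by $\tilde\rho$ and $\tilde\sigma$. Shrink $W$ so that $\tilde Z\to Z$ is finite over $W$. As $W$ is normal, $G$ acts transitively on the geometric fibres over $W$. Two valuations on $\tilde Z$ with the same image can be represented by points with values in one valuation ring and with the same image. So $G$ acts transitively on the fibres of $V(\tilde Z,\tilde D)\to V(X,D)$ over $L$. These fibres are nonempty by properness.

Each $D_i$ pulls back to a nonnegative combination of the components of $\tilde D$. Hence the composite $V(\tilde Z,\tilde D)\to V(X,D)\to\Sigma_D$ factors through $\tilde\rho$. The resulting map $\Sigma_{\tilde D}\to\Sigma_D$ is $G$-invariant, and on each simplex it is the projectivization of a linear map. Let $\Gamma=\Sigma_{\tilde D}/G$, a finite polyhedron. We obtain $q:\Gamma\to\Sigma_D$, and likewise $q':\Gamma\to\Sigma_{D'}$. The equivariant map $\tilde\sigma$ induces $s:\Gamma\to L$ with $\rho s=q$ and $\rho's=q'$. By Theorem \ref{he}, $\psi q\simeq q'$. By (T3) and symmetry, it now suffices to show that $q$ has contractible fibres.

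Fix $a\in\Sigma_D$ and let $Q\subset\Sigma_{\tilde D}$ be its inverse image. It meets each simplex in a convex polytope, and $G$ permutes these polytopes by affine maps. So $q^{-1}(a)=Q/G$ is a finite polyhedron. Let $I$ be the ideal of $X-W$. Choose $N$ so that $v(I)\le Nv(D)$ for $v=\sigma(a)$ and for all $v\in\tilde\sigma(Q)$. Let $F$ be the cell-like space of Theorem \ref{fibre}, and let $\tilde F$ be its inverse image in $V(\tilde Z,\tilde D)$. Then $\tilde F/G\to F$ is a continuous bijection of compact spaces, hence a homeomorphism.

The ratio $v(D)/v(\tilde D)$ is constant on each fibre of $\tilde\rho$. So Theorem \ref{fibre}, applied on $\tilde Z$, shows that the fibres $\tilde F_b$ of $\tilde F\to Q$ are cell-like. The fibres of the induced map $F\to Q/G$ are the quotients $\tilde F_b/G_b$ by the stabilizers. They are acyclic by (T2). By Lemma \ref{image}, $Q/G$ is contractible.
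\end{proof}

\section{Boundary divisors over an arbitrary base}

\begin{thm}\label{simple}
Let $X\leftarrow Z\to X'$ be a correspondence of schemes proper over a Noetherian scheme $S$. Then $\psi$ is a simple homotopy equivalence.
\end{thm}

We first treat a complete local base by approximation, and then reduce to that case with the sum formula.

\begin{lemma}\label{complete}
Theorem \ref{simple} holds if $S$ is the spectrum of a complete local ring.
\end{lemma}

\begin{proof}
We may assume that $X$, $X'$ and $Z$ are integral. By Cohen's theorem we may replace $S$ by $\Spec R$, where $R=C[[t_1,\dots,t_d]]$ and $C$ is a field or a complete discrete valuation ring. The homomorphism $C\to R$ is regular. By Popescu's theorem \cite{popescu}, $R$ is a filtered colimit, along local homomorphisms, of local rings $R_\nu$ of smooth $C$-algebras.

For large $\nu$, the usual limit arguments \cite[\S8]{ega} descend the following to $R_\nu$: the proper schemes $X,X',Z$ and the morphisms between them; the open set $W$; the divisors $D_i$ and $D'_i$; and the strata with their inclusions. We may assume that $W_\nu$ maps isomorphically onto open subsets of $X_\nu$ and $X'_\nu$, that $D_\nu$ and $D'_\nu$ have the same inverse image in $Z_\nu$, and that the intersections of the divisors are the disjoint unions of the descended strata.

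We claim that for large $\nu$ the scheme $X_\nu$ is regular and $D_\nu$ is SNC. Both $X$ and $\mathbb A^m_R$ are regular. So $X$ has a finite open cover on whose members it is cut out by functions $g_1,\dots,g_c$ in an open subset of some $\mathbb A^m_R$, and $D_i$ by one more function $x_i$, with the following property. At each point $x$, the $g_j$ and those $x_i$ which vanish at $x$ are linearly independent in the cotangent space of $\mathbb A^m_R$. Descend this cover and these equations as well.

A closed point $z\in X_\nu$ lies in the closed fibre, so it is the image of some $x\in X$. The local homomorphism $\OO_{\mathbb A^m_{R_\nu},z}\to\OO_{\mathbb A^m_R,x}$ shows that the descended equations which vanish at $z$ are linearly independent in the cotangent space of $\mathbb A^m_{R_\nu}$ at $z$. Since $\mathbb A^m_{R_\nu}$ is regular, the claim follows.

Let $Y$ be $X$ or a stratum. It is connected and proper over a complete local ring, so its closed fibre is nonempty and connected. This fibre surjects onto the closed fibre of $Y_\nu$, which meets every connected component of $Y_\nu$. Hence $Y_\nu$ is connected. Thus $X_\nu$ is integral and $\Sigma_{D_\nu}=\Sigma_D$. The same holds for $X'$.

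Replacing $Z_\nu$ by the reduced closure of $W_\nu$, we obtain a correspondence. It has a Galois alteration: spread it out to a scheme of finite type over $C$, apply de Jong's theorem, and localize again. So its equivalence $\psi_\nu$ is simple by Proposition \ref{alt}. The natural map $L\to L_\nu$ commutes with $\rho$ and $\rho'$. Hence $\psi_\nu\rho\simeq\rho'$ on the compact subsets of $L$, and $\psi\simeq\psi_\nu$ by Theorem \ref{he}.
\end{proof}

Let $S_1$ be an open subscheme of $\Spec\OO_{S,s}$ or of $\Spec\widehat\OO_{S,s}$. Then $X_{S_1}$ is regular and $D_{S_1}$ is SNC. For the completion, this holds because all closed points lie in the closed fibre, where the completed local rings are unchanged. By flatness the correspondence pulls back to $S_1$. Write $\Sigma(S_1)$ and $\Sigma'(S_1)$ for its dual complexes, and $\psi_{S_1}$ for its equivalence.

By flatness again, the generic point of a stratum of $D_{S_1}$ maps to the generic point of a stratum of $D$. This gives a cellular map $\Sigma(S_1)\to\Sigma(S)$. The equations of the $D_i$ form a regular system of parameters at both points, so by \eqref{mono} this map commutes with $\sigma$. It clearly commutes with $\rho$. Thus the maps $\psi$ commute strictly with these base changes.

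\begin{lemma}\label{local}
If $\psi$ is simple over every local ring of $S$, then it is simple over $S$.
\end{lemma}

\begin{proof}
Let $\mathcal P\subset S$ be the finite set of images of the generic points of the strata of $D$ and $D'$. For a subset $\mathcal Q\subset\mathcal P$ stable under generization in $\mathcal P$, let $\Sigma_{\mathcal Q}$ be the subcomplex given by the strata whose generic points map to $\mathcal Q$. Define $\Sigma'_{\mathcal Q}$ likewise.

If $\mathcal Q$ is the set of generizations of a point $s\in\mathcal P$, then $\Sigma_{\mathcal Q}=\Sigma(\Spec\OO_{S,s})$. In this case $\psi$ restricts to a simple homotopy equivalence $\Sigma_{\mathcal Q}\to\Sigma'_{\mathcal Q}$ by hypothesis. Any other nonempty $\mathcal Q$ is a union of two smaller subsets stable under generization. By (T4) and induction on $|\mathcal Q|$, the same conclusion holds for all $\mathcal Q$, and in particular for $\mathcal P$.
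\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
By Lemma \ref{local} we may assume that $S$ is local, and we use induction on $\dim S$. Let $\widehat S$ be the completion, and let $S^\circ$ and $\widehat S^\circ$ be the punctured spectra. Their local rings have smaller dimension. So $\psi_{S^\circ}$ and $\psi_{\widehat S^\circ}$ are simple by induction and Lemma \ref{local}. The map $\psi_{\widehat S}$ is simple by Lemma \ref{complete}.

The simplices of $\Sigma(S)$ outside the subcomplex $\Sigma(S^\circ)$ correspond to the strata contained in the closed fibre. These strata are the same over $S$ and over $\widehat S$. Hence
$$\Sigma(S)=\Sigma(\widehat S)\cup_{\Sigma(\widehat S^\circ)}\Sigma(S^\circ),$$
and similarly for $\Sigma'$. The theorem follows from (T4).
\end{proof}

\section{SNC sets and invariants of singularities}

As in \cite[\S7]{abw}, we reduce SNC sets to divisors by blowing up strata. Let $E$ be an SNC set in a regular scheme $X$.

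\begin{lemma}\label{blow}
There is a proper morphism $\tilde X\to X$ from a regular scheme, which is an isomorphism over $X-E$, such that the inverse image of $E$ is an SNC divisor $D$. Its components $D_Y$ are indexed by the strata $Y$ of $E$, and they satisfy the following.
\begin{enumerate}
\item The inverse image of $Y$ is $\bigcup_{Y'\subset Y}D_{Y'}$.
\item $D_Y$ and $D_{Y'}$ are disjoint unless one of $Y,Y'$ contains the other.
\end{enumerate}
\end{lemma}

\begin{proof}
List the distinct strata in an order refining inclusion, and blow up their strict transforms in turn. Let $D_Y$ be the exceptional divisor created for $Y$. Two statements hold at every stage.
\begin{enumerate}
\item[(i)] The scheme is regular. At each closed point, the exceptional divisors and the strict transforms of the remaining strata are defined by subsets of one formal regular system of parameters.
\item[(ii)] The strict transforms of two remaining strata $Y',Y''$ meet in a union of strict transforms of remaining strata contained in $Y'\cap Y''$.
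\end{enumerate}
Indeed, suppose that they hold, and let $Y$ be the next stratum. By (ii), the centre lies in the strict transform of a remaining stratum $Y'$ if $Y\subset Y'$, and is disjoint from it otherwise. The standard charts show that (i) persists. They also show that when two coordinate subspaces contain the centre, their strict transforms meet in the strict transform of their intersection. So (ii) persists.

The centre maps onto $Y$, so it lies in no earlier exceptional divisor. Together with the dichotomy just noted, this gives (1) and (2).
\end{proof}

\begin{prop}\label{nerve}
The complexes $\Sigma_E$ and $\Sigma_D$ are simple homotopy equivalent.
\end{prop}

\begin{proof}
For a stratum $Y$, let $\Sigma^Y\subset\Sigma_D$ be the dual complex of the inverse image of $Y$. The exceptional divisor of the blow-up of $X$ along $Y$ is regular and connected, so its dual complex is a point. The closure of $X-E$ in $\tilde X\times_X\mathrm{Bl}_YX$ is a correspondence between these two divisors. By Theorem \ref{he}, $\Sigma^Y$ is contractible.

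For a simplex $\Delta$ of $\Sigma_E$, let $Y(\Delta)$ be its stratum. Form the polyhedron
$$M=\bigcup_\Delta\ \Delta\times\Sigma^{Y(\Delta)}\subset\Sigma_E\times\Sigma_D .$$
The fibre of $M$ over an interior point of $\Delta$ is $\Sigma^{Y(\Delta)}$. By Lemma \ref{blow}(2), the vertices of a simplex of $\Sigma_D$ form a chain of strata, with a largest member $Y$. The fibre of $M$ over an interior point of that simplex is the union of the $\Delta$ with $Y(\Delta)\supset Y$. This union is a single closed simplex, namely the one given by $\{i:Y\subset E_i\}$ and the component $Y$. So both projections have contractible fibres, and (T3) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{blow} and Proposition \ref{nerve}, we may assume that $E$ and $E'$ are divisors. Put $U=X-E$ and $U'=X'-E'$, and let $U\leftarrow Z_0\to U'$ be proper birational $S$-morphisms. Let $W\subset Z_0$ be a dense open set on which both are open immersions. Let $Z$ be the closure of $W$ in $X\times_SX'$.

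The morphism $Z_0\to U\times_SX'$ is proper, so its image is the inverse image of $U$ in $Z$. By symmetry, this image is also the inverse image of $U'$. Thus $Z$ is a correspondence, and Theorem \ref{simple} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We may assume that $X$ and $X'$ are connected. Apply Lemma \ref{blow} to both. Replace $Z$ by the reduced closure, in $\tilde X\times_XZ\times_{X'}\tilde X'$, of a common dense open set. The result follows from Proposition \ref{nerve}, Theorem \ref{he} and Proposition \ref{alt}.
\end{proof}

\begin{cor}
Let $S$ be a Noetherian scheme and $S_0\subset S$ a closed subset. Consider proper birational morphisms $f:X\to S$ such that $X$ is regular and $f^{-1}(S_0)$ is an SNC set. The simple homotopy type of $\Sigma_{f^{-1}(S_0)}$ does not depend on $f$. If $S$ is regular, and $S_0$ is nonempty, regular, connected and nowhere dense, then this complex is contractible.
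\end{cor}

\begin{proof}
The first statement is a case of Theorem \ref{main}. For the second, compare $f$ with the identity of $S$.
\end{proof}

\begin{cor}
Let $X$ be regular, proper and flat over a complete discrete valuation ring with fraction field $K$. Suppose that the reduced special fibre $D$ is an SNC divisor. The multiplicities and the residue field are arbitrary.
\begin{enumerate}
\item The simple homotopy type of $\Sigma_D$ depends only on the birational class of $X_K$.
\item If $X_K$ is projective, the inclusion of the skeleton $\Sigma_D$ in the Berkovich space $X_K^{\rm an}$ is a homotopy equivalence, with homotopy inverse $\rho$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Theorem \ref{main}. For (2), rescaling identifies $X_K^{\rm an}$ with $V(X,D)$. By Hrushovski and Loeser \cite[\S14]{hl}, there is a homotopy equivalence $\alpha$ from $X_K^{\rm an}$ to a finite polyhedron. Theorem \ref{fibre} with $I=\OO_X$ and Lemma \ref{smale} give $\alpha\simeq\alpha\sigma\rho$. Hence $\sigma\rho\simeq\mathrm{id}$.
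\end{proof}

\begin{thebibliography}{AKMW}

\bibitem[AKMW]{akmw} D. Abramovich, K. Karu, K. Matsuki, J. W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002).

\bibitem[AT]{at} D. Abramovich, M. Temkin, \emph{Functorial factorization of birational maps for qe schemes in characteristic $0$}, Algebra Number Theory 13 (2019).

\bibitem[ABW]{abw} D. Arapura, P. Bakhtary, J. W{\l}odarczyk, \emph{Weights on cohomology, invariants of singularities, and dual complexes}, Math. Ann. 357 (2013); arXiv:1102.4370.

\bibitem[B1]{ber90} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[B2]{ber99} V. Berkovich, \emph{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. 137 (1999).

\bibitem[BM]{bm} P. Berthelot, W. Messing, \emph{Th\'eorie de Dieudonn\'e cristalline III}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

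\bibitem[BMS]{bms} B. Bhatt, M. Morrow, P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[Br]{bredon} G. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[BG]{bg} K. Brown, S. Gersten, \emph{Algebraic $K$-theory as generalized sheaf cohomology}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[Bu]{burke} A. Burke, \emph{The dual complex and RC-invariant functors}, arXiv:2610.30608.

\bibitem[C]{chapman} T. A. Chapman, \emph{Cell-like mappings of Hilbert cube manifolds: applications to simple homotopy theory}, Bull. Amer. Math. Soc. 79 (1973).

\bibitem[dFKX]{dfkx} T. de Fernex, J. Koll\'ar, C. Xu, \emph{The dual complex of singularities}, Adv. Stud. Pure Math. 74 (2017).

\bibitem[dJ]{dj} A. J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier 47 (1997).

\bibitem[EGA]{ega} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV$_3$}, Publ. Math. IH\'ES 28 (1966).

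\bibitem[HL]{hl} E. Hrushovski, F. Loeser, \emph{Non-Archimedean tame topology and stably dominated types}, Ann. of Math. Studies 192, 2016.

\bibitem[K]{ked} K. Kedlaya, \emph{Nonarchimedean geometry of Witt vectors}, Nagoya Math. J. 209 (2013).

\bibitem[KS]{ks} M. Kontsevich, Y. Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, The unity of mathematics, Birkh\"auser, 2006.

\bibitem[L]{lueck} W. L\"uck, \emph{A basic introduction to surgery theory}, ICTP Lecture Notes 9, 2002.

\bibitem[MN]{mn} M. Musta\c{t}\u{a}, J. Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. 2 (2015).

\bibitem[N]{nicaise} J. Nicaise, \emph{Berkovich skeleta and birational geometry}, arXiv:1409.5229.

\bibitem[Pa]{payne} S. Payne, \emph{Boundary complexes and weight filtrations}, Michigan Math. J. 62 (2013).

\bibitem[Po]{popescu} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986).

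\bibitem[Sp]{spanier} E. Spanier, \emph{Algebraic topology}, McGraw-Hill, 1966.

\bibitem[St]{step} D. Stepanov, \emph{A note on the dual complex associated to a resolution of singularities}, arXiv:math/0509588.

\bibitem[T]{th} A. Thuillier, \emph{G\'eom\'etrie toro\"idale et g\'eom\'etrie analytique non archim\'edienne. Application au type d'homotopie de certains sch\'emas formels}, Manuscripta Math. 123 (2007).

\end{thebibliography}
\end{document}
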